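\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\AM}{\mathrm{AM}}
\newcommand{\INT}{\mathrm{INT}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Good}{\mathrm{Good}}
\newcommand{\Safe}{\mathrm{Safe}}
\newcommand{\Low}{\mathrm{Low}}
\newcommand{\High}{\mathrm{High}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}

\title{Matching Sparsifiers of Subquadratic Size:\\ An Arthur--Merlin Barrier at $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

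\begin{document}
\maketitle

\begin{abstract}
A matching sparsifier is a small subgraph that can stand in for a massive graph, whatever edges arrive later. The edge-degree constrained subgraph (EDCS) does this with $O(n)$ edges and approximation ratio $2/3-\epsilon$. It has been open for over a decade whether any fixed ratio above $2/3$ is possible with $n^{2-\delta}$ edges for a constant $\delta>0$.

\smallskip
We prove that a positive answer would solve a long-standing problem in complexity theory. If any sparsifier, one-way protocol or single-pass streaming algorithm of size $n^{2-\delta}$ beats $2/3$, then deciding whether two subsets of $[2N]$ share exactly $N$ elements needs $N^{1/3-o(1)}$ bits of Arthur--Merlin communication. To our knowledge, no superlogarithmic lower bound is known in this model for any explicit function.

\smallskip
The proof turns an Arthur--Merlin protocol into a graph. From a protocol of cost $N^{1/3-\Omega(1)}$ we build Ruzsa--Szemer\'edi graphs with $n^{1-\delta}$ induced matchings, each covering almost half of the vertices.
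\end{abstract}

\section{Introduction}

A \emph{matching} is a set of edges with pairwise distinct endpoints. When a graph is too large for one machine, a standard way to find a large matching is to shrink each part of the graph and solve the problem on what is left. The quality of the answer then depends on how well a graph can be shrunk before the rest of the input is seen.

\paragraph{Matching Sparsifiers:} The best-known tool for this task is the edge-degree constrained subgraph (EDCS) of Bernstein and Stein~\cite{BS15}, whose ratio of $2/3$ recurs in many models~\cite{AB19}. Azarmehr, Behnezhad and Roghani~\cite{ABR24} showed that a $(6,5)$-EDCS of a bipartite graph contains a $0.677$-approximate matching, and expressed the hope that this would help in going beyond $2/3$. Their guarantee concerns the subgraph on its own. We study the guarantee needed when further edges may arrive, and ask why it has resisted improvement even with $n^{1.99}$ edges.

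\subsection*{Background}

We write $\mu(G)$ for the size of a maximum matching of $G$.

\begin{definition}
A subgraph $H$ of a bipartite graph $G$ is an \emph{$\alpha$-sparsifier} if $\mu(H\cup G')\ge\alpha\cdot\mu(G\cup G')$ for every graph $G'$, possibly with new vertices, such that $G\cup G'$ is bipartite.
\end{definition}

\begin{proposition}[\cite{GKK12,AB19}]
For every fixed $\epsilon>0$, every $n$-vertex bipartite graph has a $(2/3-\epsilon)$-sparsifier with $O(n)$ edges.
\end{proposition}

More generally, in a \emph{one-way protocol} Alice holds $G$ and sends one message to Bob, who holds $G'$. With probability at least $2/3$, Bob must output an $\alpha$-approximate matching of $G\cup G'$. Sparsifiers and single-pass streaming algorithms both give such protocols.

Goel, Kapralov and Khanna~\cite{GKK12} tied ratios above $2/3$ to \emph{Ruzsa--Szemer\'edi (RS) graphs}, whose edges split into many induced matchings of linear size. Building on Fischer et al.~\cite{FLNRRS02}, they showed that beating $2/3$ takes $n^{1+\Omega(1/\log\log n)}$ bits. Related graphs underlie the recent proof that greedy is optimal in single-pass semi-streaming~\cite{AJX26}.

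Upper bounds have stayed close to $n^2$. The regularity lemma gives algorithms with $o(n^2)$ space~\cite{ABKL23}. For RS graphs whose matchings cover nearly half of the vertices, Fox, Huang and Sudakov~\cite{FHS17} save a factor of roughly $\log n$. No polynomial saving is known for either problem.

The second problem in this paper looks unrelated. In \emph{Arthur--Merlin (AM) communication}~\cite{BFS86}, Alice and Bob toss public coins. An untrusted prover, who sees the coins and both inputs, then sends a short proof that each player checks separately. Proving a superlogarithmic lower bound for an explicit function is a well-known open problem in this model~\cite{Kla11,GPW16}.

\subsection*{Our Contribution}

We show that the first problem is at least as hard as the second. Let $\INT_N$ be the function in which Alice and Bob hold subsets of $[2N]$ and must decide whether their intersection has exactly $N$ elements.

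\begin{theorem}\label{thm:barrier}
Suppose that one of the following holds for some constants $\epsilon,\delta>0$ and all large $n$.
\begin{enumerate}
\item Every $n$-vertex bipartite graph has a $(2/3+\epsilon)$-sparsifier with $O(n^{2-\delta})$ edges.
\item A randomized one-way protocol, or a single-pass streaming algorithm, finds a $(2/3+\epsilon)$-approximate bipartite matching using $O(n^{2-\delta})$ bits.
\item The edges of a bipartite graph with $n$ vertices per side cannot be partitioned into $n^{1-\delta}$ or more induced matchings of size at least $(1/2-\epsilon)n$.
\end{enumerate}
Then $\AM(\INT_N)\ge N^{1/3-o(1)}$.
\end{theorem}

\paragraph{Our Results:} Theorem~\ref{thm:barrier} assumes nothing about the form of the sparsifier or the time taken to compute it. It applies to every ratio above $2/3$, while linear size suffices for every ratio below.

The third item also bears on dynamic matching. The update times of the algorithms in~\cite{BG24,AKK25} are bounded by the number of linear-size matchings in an \emph{ordered} RS graph, and every RS graph is an ordered one. Bounding that number by $n^{1-\delta}$ would therefore give the same AM lower bound.

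We do not decide whether $2/3$ can be beaten with $n^{2-\delta}$ edges, and we prove no unconditional lower bound for matching. It is plausible that $\INT_N$ is hard for AM. The theorem says that any such sparsifier comes with a proof of this hardness.

\paragraph{Our Analysis:} We assume a cheap AM protocol and construct a dense RS graph. Its matchings are indexed by \emph{colors}. For each edge of color $v$, every other color must be absent from at least one endpoint, although a typical vertex sees almost half of all colors.

First, we arrange that a single hyperplane isolates $v$ among the colors allowed at the right endpoint. The hyperplane comes from a short list known to the left endpoint. Second, we use the protocol to replace the hyperplane by a short \emph{token}. The left endpoint discards the few colors on which the protocol errs, and the token reveals almost nothing about the hyperplane. Third, we record tokens in a small state attached to each vertex. An edge adds a few tokens to this state, and only a color that owns one of them can be present at both endpoints.

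The first step uses points on a sphere, as do Behrend~\cite{Beh46} and Alon, Moitra and Sudakov~\cite{AMS12}, together with a random covering by balls. The second uses additive secret sharing and Newman's sampling argument~\cite{New91}. The third uses shifts along nearly orthogonal vectors, as in~\cite{FLNRRS02}, and the size-biasing idea of the Stein--Chen method. The passage from RS graphs to matching lower bounds is due to~\cite{GKK12}.

\section{Preliminaries}

A matching is \emph{induced} if no other edge of the graph joins two of its endpoints. We write $|z|$ for the Euclidean norm. Distances between distributions are in total variation.

A \emph{cover} of cost $c$ is a list of at most $2^c$ rectangles $X\times Z$, where $X$ is a set of Alice's inputs and $Z$ is a set of Bob's. It accepts the inputs in their union. An \emph{AM protocol} of cost $c$ and error $\xi$ for a function $f$ is a distribution over covers of cost $c$ that, on each input, agrees with $f$ with probability at least $1-\xi$. The least cost at error $1/3$ is $\AM(f)$.

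This differs from Merlin--Arthur communication, where the proof is sent before the coins are tossed and $\INT_N$ costs $\widetilde O(\sqrt N)$~\cite{AW09}.

\begin{proposition}\label{prop:orth}
Let $p$ be prime, $D\le N$ and $0<\xi<1/3$. Deciding whether $\ip wz=0$ for $w,z\in\F_p^D$ has an AM protocol of error $\xi$ and cost $O\big((\AM(\INT_N)+1)\log^2p\cdot\log(pD/\xi)\big)$.
\end{proposition}

\begin{proof}
Intersecting covers adds their costs, and a union of $r$ covers adds $\log r$ to the largest cost. So the majority of $r$ independent covers of cost $c$ is a cover of cost $r(c+1)$, and it has error $e^{-\Omega(r)}$.

Let $B=\lceil\log_2p\rceil$, and write $w=\sum_{a<B}2^aw^{(a)}$ and $z=\sum_{b<B}2^bz^{(b)}$ with $0/1$ vectors. For $0\le j\le D$, the test $\ip{w^{(a)}}{z^{(b)}}=j$ becomes an instance of $\INT_N$ after adding $N-j$ common elements. Sample a cover of error $\xi/(B^2(D+1))$ for each triple $(a,b,j)$. For each table $(j_{ab})$ with $\sum 2^{a+b}j_{ab}\equiv0\pmod p$, intersect the corresponding $B^2$ covers. Then take the union over these tables. The result is correct on any input on which all sampled covers are correct.
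\end{proof}

\section{Dense RS Graphs via Arthur--Merlin Protocols}\label{sec:main}

In this section we assume that, for some constant $0<\gamma<1/3$,
\begin{equation}\label{eq:hyp}
\AM(\INT_N)\le N^{1/3-\gamma}\quad\text{for infinitely many $N$.}
\end{equation}
Fix small constants $\epsilon,\delta>0$. Let $\eta=\gamma/20$ and fix an integer $k>3/(\eta\delta)$. For a large $N$ as in \eqref{eq:hyp}, let $d$ be the largest power of two with $D:=kd+1\le N$, and let $m=\lceil d^\eta\rceil$. Asymptotic notation refers to $d\to\infty$. It may hide dependence on $\epsilon,\delta,\gamma$, and is uniform in everything else.

We describe the three ingredients in turn and then assemble the graph.

\subsection{Isolating a Color by a Hyperplane}

This step does not use the protocol. For $u\in\Z^{kd}$ and a prime $p$, write $\hat u=(u,1)\in\F_p^D$.

\begin{lemma}\label{lem:geo}
There are an integer $M=d^{k\eta+3+o(1)}$, a prime $p=d^{O(1)}$, a set of colors $U\subseteq\Z^{kd}$ with $|U|\ge d^{(k\eta-o(1))d}$, and a map $s:U\to\Z_M^d$ with the following property. To all $x,y\in\Z_M^d$ we can assign sets $W(x)\subseteq\F_p^D$ and $\Good(y)\subseteq U$ such that:
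\begin{enumerate}
\item $|W(x)|\le e^{O(m^4)}$ and $|\Good(y)|\ge(1-\epsilon)|U|$;
\item if $y=x+s(v)$ and $v\in\Good(y)$, then there is $w\in W(x)$ such that $v$ is the only color $u\in\Good(y)$ with $\ip w{\hat u}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Colors.} At most $e^d\big(\sum_{j\in\Z}e^{-j^2}\big)^d\le5^d$ integer vectors have squared norm at most $d$. Choosing greedily, and then keeping the most common norm, we obtain at least $(m/5)^d/(dm^2)$ vectors in $\{1,\dots,m\}^d$ of equal norm and with pairwise squared distances at least $d$.

Multiply each of them coordinatewise by each row of a $d\times d$ Hadamard matrix, and call the resulting set $\mathcal C$. Its vectors have equal norm, at most $m\sqrt d$. Two rows differ in $d/2$ places, so squared distances are still at least $d$. The columns are orthogonal, so
\begin{equation}\label{eq:iso}
\E_{z\in\mathcal C}\ip ez^2\le m^2|e|^2\qquad\text{for every $e\in\R^d$.}
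\end{equation}
Let $U=\mathcal C^k$. Fix a constant $C\ge1$ with $2k/C^2\le\epsilon$. For $i\in[k]$ put
\[
\Lambda_i=d(8m)^i,\qquad s_i(u)=\sum_{j\le i}\Lambda_ju_j,\qquad r_i=\frac{\Lambda_id}{16Cm},\qquad \bar r_i=r_i\sqrt{1+\frac{1100C^2m^4}{d}}.
\]
Let $s_0=0$, $M=d^2\Lambda_k$ and $s=s_k\bmod M$. Summing a geometric series gives
\begin{equation}\label{eq:norms}
|s_i(u)|\le2m\sqrt d\,\Lambda_i,\qquad |s_{i-1}(u)|\le\sqrt d\,\Lambda_i/4.
\end{equation}

\emph{Centers.} Let $V(r)$ be the number of integer vectors of norm at most $r$. Since $r_i\ge d^2/(2C)$, comparing volumes gives
\[
\frac{V(\bar r_i)}{V(r_i)}\le\Big(\frac{\bar r_i+\sqrt d}{r_i-\sqrt d}\Big)^d=e^{O(m^4)}.
\]
Make each point of $\Z_M^d$ an \emph{$i$-center} independently with probability $d^2/V(r_i)$. Note that $\bar r_i<M/2$. By the Chernoff bound, except with probability $e^{-\Omega(d^2)}$ a given point has an $i$-center within distance $r_i$ and has at most $e^{O(m^4)}$ of them within distance $\bar r_i$. There are only $e^{O(d\log d)}$ points, so we can fix centers for which this holds everywhere. For each point $q$, fix an integer vector $e_i(q)$ of norm at most $r_i$ such that $q-e_i(q)$ is an $i$-center.

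\emph{Good colors.} Define $e_i(y,u)=e_i\big(y-\sum_{j>i}\Lambda_ju_j\big)$, which does not depend on $u_1,\dots,u_i$. Put $u\in\Good(y)$ if, for every $i$,
\[
|\ip{e_i(y,u)}{u_i}|\le Cmr_i\qquad\text{and}\qquad|\ip{e_i(y,u)}{s_i(u)}|\le2Cm\Lambda_ir_i.
\]
By \eqref{eq:iso} and the triangle inequality, the two inner products have $L^2$ norms at most $mr_i$ and $2m\Lambda_ir_i$ for uniform $u$. So at most a $2k/C^2\le\epsilon$ fraction of the colors are not good.

\emph{Isolation.} Let $y=x+s(v)$ with $v\in\Good(y)$, and put $w_i=e_i(y,v)-s_i(v)$. Then $x-w_i$ is an $i$-center, and
\[
|w_i|^2\le r_i^2+4Cm\Lambda_ir_i+4m^2d\Lambda_i^2\le\bar r_i^2.
\]
Thus $w_i$ lies in a list of $e^{O(m^4)}$ vectors that depends only on $x$ and $i$.

Let $u\in\Good(y)$ differ from $v$. Take the largest $i$ with $u_i\ne v_i$, and set $z=v_i-u_i$. Then $e_i(y,u)=e_i(y,v)$, so
\[
|\ip{e_i(y,v)}z|\le2Cmr_i=\Lambda_id/8.
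\]
Equal norms give $\ip{v_i}z=|z|^2/2$. By \eqref{eq:norms} and $|z|\ge\sqrt d$,
\[
\ip{s_i(v)}z\ge\Lambda_i\Big(\frac{|z|^2}2-\frac{\sqrt d\,|z|}4\Big)\ge\frac{\Lambda_id}4.
\]
Hence $\ip{w_i}{v_i-u_i}\ne0$.

It remains to merge the $k$ tests into one. Let $H=4Mmd$ and choose a prime $p\in(H^k,2H^k]$. Each integer $\ip{w_j}{v_j-u_j}$ has absolute value at most $H/2$, and one of them is nonzero. So $\sum_jH^{j-1}\ip{w_j}{v_j-u_j}$ is nonzero and has absolute value below $p$. Let $W(x)$ consist of all vectors $(w_1,Hw_2,\dots,H^{k-1}w_k,b)$ with each $w_i$ in its list and $b\in\F_p$. Choosing $b$ so that $\ip w{\hat v}=0$ gives the second item. The first holds because $p=e^{o(m^4)}$.
\end{proof}

\subsection{Replacing the Hyperplane by a Token}

We now use the protocol. Each color $u$ will own a set $T(u)$ of tokens. In the next lemma, the token is uniform in $T(v)$ whichever hyperplane it certifies. This is what will let the edges of color $v$ spread evenly over the right side.

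\begin{lemma}\label{lem:token}
Let $\ell=d^{1/3-\gamma/2}$. There are a universe of at most $2^\ell$ tokens, subsets $T(u)$ for $u\in U$ of a common size $R\to\infty$, a random seed $\omega$, and sets $\Safe(x,\omega)\subseteq U$ such that:
\begin{enumerate}
\item $\Pr_\omega[u\notin\Safe(x,\omega)]=o(1)$ for all $x$ and $u$;
\item if $w\in W(x)$ and $\ip w{\hat v}=0$, then $\omega$ can be coupled with a uniform token $a\in T(v)$ so that, with probability $1-o(1)$,
\begin{equation}\label{eq:sound}
\text{every $u\in\Safe(x,\omega)$ with $a\in T(u)$ satisfies $\ip w{\hat u}=0$.}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi=e^{-m^5}$. By \eqref{eq:hyp} and Proposition~\ref{prop:orth}, orthogonality in $\F_p^D$ has a protocol of error $\xi$ and cost $c\le d^{1/3-3\gamma/4+o(1)}$. We symmetrize it: choose a uniform $A\in\mathrm{GL}_D(\F_p)$ and apply the protocol to $(A^{-\top}w,Az)$. This changes neither cost nor error. For a cover $\pi$, let $\pi(w,z)$ be the index of its first rectangle containing $(w,z)$, or $\bot$ if there is none.

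\emph{Two shares hide the hyperplane.} Fix $z\ne0$, a vector $w$ in $V:=z^\perp$, and a cover $\pi_1$ of cost $c$. Let $w',w''$ be independent and uniform in $V$. For another cover $\pi_2$, let $\theta(\pi_1,\pi_2,w,z)$ be the distance between the laws of
\[
\big(\pi_1(w',z),\,\pi_2(w-w',z)\big)\qquad\text{and}\qquad\big(\pi_1(w',z),\,\pi_2(w'',z)\big).
\]
We claim that $\E\,\theta\le\xi$ when $\pi_2$ is drawn from the symmetrized protocol.

Condition on the cover before symmetrization and on $Az$. Then $A^{-\top}$ restricts to a uniformly random isomorphism from $V$ to $(Az)^\perp$. For two indices $i_1,i_2$, possibly $\bot$, consider
\[
S_1=\{w-w':w'\in V,\ \pi_1(w',z)=i_1\},\qquad S_2=\{w''\in V:\pi_2(w'',z)=i_2\}.
\]
The set $S_1$ is fixed, and $S_2$ is the preimage of a fixed set under the random isomorphism. Let $\sigma_1,\sigma_2$ be their densities in $V$.

The isomorphism maps a nonzero vector to a uniform nonzero vector, and a linearly independent pair to a uniform such pair. All but an $O(p/|V|)$ fraction of pairs are independent. So the first two moments of $|S_1\cap S_2|/|V|$ are $\sigma_1\sigma_2$ and $(\sigma_1\sigma_2)^2$, up to $O(p/|V|)$. It follows that
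\[
\E\,\Big|\frac{|S_1\cap S_2|}{|V|}-\sigma_1\sigma_2\Big|=O\big(\sqrt{p/|V|}\big).
\]
The two terms on the left are the probabilities of $(i_1,i_2)$ under the two laws. Summing over at most $(2^c+1)^2$ pairs proves the claim, since $|V|=p^{D-1}$ and $c+m^5=o(D)$.

\emph{Few covers suffice.} Sample two lists of $L=\lceil D^2/\xi^2\rceil$ independent covers. We apply Hoeffding's inequality with deviation $\xi$, and a union bound over $O(Lp^{2D})$ events. This lets us fix the lists so that:
\begin{itemize}
\item on each input, at most a $2\xi$ fraction of either list errs;
\item for each $\pi_1$ in the first list, $z\ne0$ and $w\in z^\perp$, the average of $\theta(\pi_1,\pi_2,w,z)$ over the second list is at most $2\xi$.
\end{itemize}

\emph{Tokens.} A \emph{transcript} is a tuple $(\pi_1,\pi_2,i_1,i_2)$ consisting of one entry of each list and two indices. Let $\mathcal I$ be the set of transcripts. For a color $u$, define a distribution $P_u$ on $\mathcal I$ as follows. Choose $\pi_1,\pi_2$ uniformly, choose independent uniform $w',w''\in\hat u^\perp$, and set $i_1=\pi_1(w',\hat u)$ and $i_2=\pi_2(w'',\hat u)$.

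Let $R=\lceil|\mathcal I|/\xi\rceil$. Round each number $RP_u(I)$ to its floor or ceiling $n_u(I)$ so that the sum remains $R$. The tokens are the elements of $\mathcal I\times[R]$, and
\[
T(u)=\{(I,j):j\le n_u(I)\}.
\]
There are $2^{O(c+m^5)}\le2^\ell$ tokens. The transcript of a uniform token in $T(u)$ has law within $\xi$ of $P_u$, and always lies in the support of $P_u$.

\emph{Seeds.} The seed is $\omega=(\pi_1,\pi_2,w_0)$, with uniform entries of the two lists and a uniform $w_0\in\F_p^D$. Let $f=(0,\dots,0,1)$. Put $u\in\Safe(x,\omega)$ if, for all $w\in W(x)$ and $b\in\F_p$,
\[
\text{$\pi_1$ is correct on $(w_0-bf,\hat u)$\quad and\quad $\pi_2$ is correct on $(w-w_0+bf,\hat u)$.}
\]
This fails with probability at most $4\xi p|W(x)|=o(1)$, which proves the first item.

For the second item, set $w'=w_0-\ip{w_0}{\hat v}f$, which is uniform in $\hat v^\perp$. Form the transcript
\[
I=\big(\pi_1,\pi_2,\pi_1(w',\hat v),\pi_2(w-w',\hat v)\big).
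\]
Its law is within $2\xi$ of $P_v$, and it contains $\bot$ with probability at most $4\xi$. So we can couple $\omega$ with a uniform $a\in T(v)$ such that, with probability at least $1-7\xi$, the transcript of $a$ is $I$ and contains no $\bot$.

On this event, $I$ names rectangles $X_1\times Z_1$ of $\pi_1$ and $X_2\times Z_2$ of $\pi_2$, with $w'\in X_1$ and $w-w'\in X_2$. If $a\in T(u)$, then $P_u(I)>0$, and so $\hat u\in Z_1\cap Z_2$. Hence $\pi_1$ accepts $(w',\hat u)$ and $\pi_2$ accepts $(w-w',\hat u)$. If $u$ is also safe, both inner products are zero, and so is their sum $\ip w{\hat u}$.
\end{proof}

\subsection{Recording Tokens in a Small State}

We would like each vertex to carry a set of tokens, and each edge to add a few. Listing such a set would take too many bits. We instead represent it by a Gaussian vector of dimension about $\ell^3$.

\begin{lemma}\label{lem:state}
There are a constant $K$, a set $\Omega$ with $|\Omega|\to\infty$ and $\log|\Omega|=o(d)$, and subsets $\Low(u),\High(u)\subseteq\Omega$ for $u\in U$, with the following property. For each color $v$ there is a randomized procedure that takes $Q\in\Omega$ and $a_1,\dots,a_K\in T(v)$, and either fails or returns some $Q'\in\Omega$. Moreover:
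\begin{enumerate}
\item if it returns $Q'$, then $Q\in\Low(v)$ and $Q'\in\High(v)$;
\item if it returns $Q'$, and $u$ is a color with $Q\in\Low(u)$ and $Q'\in\High(u)$, then $T(u)$ contains one of $a_1,\dots,a_K$;
\item if $Q,a_1,\dots,a_K$ are independent and uniform, then
\[
\sum_{Q'\in\Omega}\min\big\{\Pr[\text{it returns }Q'],\,1/|\Omega|\big\}\ge\frac12-\epsilon-o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose integers $\lambda<K$, depending only on $\epsilon$, such that the Poisson distribution $\Po$ of mean $\lambda$ gives mass at least $1/2-\epsilon$ to each of $[0,\lambda]$ and $(\lambda,K]$. Choose weights $\nu(j,j')\ge0$ for $0\le j\le\lambda<j'\le K$, of total mass $1/2-\epsilon$, with both marginals bounded by $\Po$.

Let $\kappa=1/(\ell\log^2d)$. Assign a unit vector $\phi_a\in\R^h$ to each token $a$ so that $|\ip{\phi_a}{\phi_b}|\le\kappa$ for $a\ne b$. Normalized random sign vectors achieve this with $h=O(\ell/\kappa^2)\le d^{1-\gamma}$.

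Let $\Gamma$ be the standard Gaussian measure on $\R^h$. The \emph{height} of a token $a$ at $g\in\R^h$ is $\ip g{\phi_a}$. Choose $\tau$ so that a standard Gaussian exceeds $\tau$ with probability $\lambda/R$. Then $\tau\to\infty$ and $\tau=O(\sqrt\ell)$. Let $Y_u(g)$ be the number of tokens in $T(u)$ of height at least $\tau$.

Set $\Delta=1/(\sqrt\ell\log d)$, so that $\tau\Delta=o(1)$. Call $g$ \emph{clear} for $v$ if no token in $T(v)$ has height within $\Delta$ of $\tau$. The Gaussian density on that interval is $O(\tau\lambda/R)$. Hence $g\sim\Gamma$ is clear with probability $1-O(\lambda\tau\Delta)=1-o(1)$.

\emph{Raising a token.} To \emph{raise} $a$ at $g$, draw a standard Gaussian $\zeta$ conditioned on $\zeta\ge\tau$, and move to
\[
g'=g+(\zeta-\ip g{\phi_a})\phi_a.
\]
Call the move \emph{short} if $|g'-g|\le3\tau$. A short move changes every other height by at most $3\tau\kappa=o(\Delta)$.

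Suppose that $g\sim\Gamma$ and that $a$ is uniform in $T(v)$. Given $a$, the law of $g'$ is $\Gamma$ conditioned on $a$ having height at least $\tau$. Averaging over $a$, we see that $g'$ has density $Y_v/\lambda$ with respect to $\Gamma$.

With probability $1-o(1)$, the point $g$ is clear, the move is short, and $a$ starts below $\tau$. In that case $Y_v(g')=Y_v(g)+1$. Writing $p_j=\Gamma(Y_v=j)$, we obtain for each fixed $j$
\[
p_j=\frac{j+1}\lambda\,p_{j+1}+o(1).
\]
Since $\E_\Gamma Y_v=\lambda$, no mass escapes to infinity, and so $p_j=\Po(j)+o(1)$.

Let $\Gamma_j$ be $\Gamma$ conditioned on $Y_v=j$. The events $Y_v(g)=j$ and $Y_v(g')=j+1$ have probability bounded away from zero, and differ with probability $o(1)$. Conditioned on the second, $g'$ has law exactly $\Gamma_{j+1}$. Therefore
\begin{equation}\label{eq:slice}
\text{raising a uniform token of $T(v)$ takes $\Gamma_j$ to within $o(1)$ of $\Gamma_{j+1}$.}
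\end{equation}

\emph{Cells.} Cut each axis into $d^6$ intervals of equal Gaussian measure, and let $\Omega$ be the set of product cells. Then $\log|\Omega|=6h\log d=o(d)$. With probability $1-o(1)$, every coordinate of $g\sim\Gamma$ has absolute value at most $2\sqrt{\ln d}$. The Gaussian density is at least $d^{-3}$ within distance $1$ of such a value. So the cell of $g$ then has sides at most $d^{-3}$ and diameter less than $\Delta/2$.

Put a cell in $\Low(u)$ if, at each of its points, at most $\lambda$ tokens of $T(u)$ have height at least $\tau-\Delta/2$. Put it in $\High(u)$ if $Y_u>\lambda$ at each of its points.

\emph{The procedure.} Draw $g$ from $\Gamma$ conditioned on the cell $Q$, and let $j=Y_v(g)$. Fail if $j>\lambda$. Otherwise choose $j'$ with probability $\nu(j,j')/\Po(j)$, failing with the remaining probability. Raise $a_1,\dots,a_{j'-j}$ in turn, and let $Q'$ be the cell of the final point. Return $Q'$ if all moves were short, $Q\in\Low(v)$ and $Q'\in\High(v)$. Otherwise fail.

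The first item holds by definition. In the second item, some token of $T(u)$ went from height below $\tau-\Delta/2$ to height at least $\tau$. A token that was not raised moved by at most $3K\tau\kappa<\Delta/2$, so this token was raised.

For the third item, first ignore the final checks. By \eqref{eq:slice}, the law of the final point is within $o(1)$ of the measure $\sum_{j,j'}\nu(j,j')\Gamma_{j'}$. This measure has mass $1/2-\epsilon$ and is at most $(1+o(1))\Gamma$, which gives the bound.

Given $j$ and $j'$, each point visited has law within $o(1)$ of some $\Gamma_i$ with $i\le K$, and $\Gamma_i\le O(1)\cdot\Gamma$. So, except with probability $o(1)$, all moves are short, and the first and last points are clear and lie in cells of diameter less than $\Delta/2$. The final checks then pass.
\end{proof}

\subsection{The Graph}

Let $J=|\Omega|^4$. Each side of the graph is a copy of $\Z_M^d\times\Omega\times[J]$, and so has $n=M^d|\Omega|^5$ vertices. Draw independent seeds $\omega_{j,r}$ for $j\in[J]$ and $r\in[K]$. For each color $u$, define a set on each side:
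\begin{align*}
A_u&=\{(x,Q,j):Q\in\Low(u)\text{ and }u\in\Safe(x,\omega_{j,r})\text{ for all }r\},\\
B_u&=\{(y,Q',j'):Q'\in\High(u)\text{ and }u\in\Good(y)\}.
\end{align*}

To build the matching $M_v$, consider each $x$ such that $v\in\Good(y)$, where $y=x+s(v)$. Fix a vector $w=w(x,v)$ given by Lemma~\ref{lem:geo}. Each left vertex $(x,Q,j)$ does the following with fresh randomness.
\begin{enumerate}
\item For each $r\in[K]$, it draws $a_r\in T(v)$ from the coupling of Lemma~\ref{lem:token}, conditioned on the seed $\omega_{j,r}$.
\item It runs the procedure of Lemma~\ref{lem:state} on $Q,a_1,\dots,a_K$.
\item It \emph{requests} $Q'$ if the procedure returns $Q'$ and, for every $r$, we have $v\in\Safe(x,\omega_{j,r})$ and the pair $(\omega_{j,r},a_r)$ satisfies \eqref{eq:sound}.
\end{enumerate}
For each $Q'$, we match as many requesting vertices as possible to distinct right vertices $(y,Q',j')$ with $j'\in[J]$. The map $x\mapsto x+s(v)$ is injective, so $M_v$ is a matching. Its edges go from $A_v$ to $B_v$. The graph is the union of all the $M_v$.

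\begin{theorem}\label{thm:rs}
Assume \eqref{eq:hyp}. For all $\epsilon,\delta>0$ and infinitely many $n$, there is a bipartite graph with $n$ vertices per side whose edges split into at least $n^{1-\delta}$ induced matchings, each of size at least $(1/2-3\epsilon)n$.
\end{theorem}

The theorem follows from two claims: the matchings are induced, and they are large on average.

\begin{claim}\label{clm:induced}
If an edge of $M_v$ joins $A_u$ to $B_u$, then $u=v$. In particular, the matchings are edge-disjoint and induced.
\end{claim}

\begin{proof}
Let the edge join $(x,Q,j)$ to $(y,Q',j')$. Since $Q\in\Low(u)$ and $Q'\in\High(u)$, Lemma~\ref{lem:state} shows that $T(u)$ contains one of the tokens $a_r$ used for this edge. Since $u\in\Safe(x,\omega_{j,r})$, condition \eqref{eq:sound} gives $\ip{w(x,v)}{\hat u}=0$. Since $u\in\Good(y)$, Lemma~\ref{lem:geo} gives $u=v$.
\end{proof}

\begin{claim}\label{clm:large}
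For large $d$ and a uniform color $v$, we have $\E|M_v|\ge(1/2-2\epsilon)n$.
\end{claim}

\begin{proof}
Fix $x$ and $v$ with $v\in\Good(x+s(v))$. Let $\beta(Q')$ be the probability that $(x,Q,1)$ requests $Q'$, over a uniform $Q$, the seeds and all other choices. In this experiment $Q,a_1,\dots,a_K$ are independent and uniform. By Lemma~\ref{lem:token}, the conditions on the seeds in step 3 fail with probability $o(1)$. So Lemma~\ref{lem:state} gives
\[
\sum_{Q'}\min\{\beta(Q'),1/|\Omega|\}\ge1/2-\epsilon-o(1).
\]
Let $X_{Q'}$ be the number of vertices $(x,Q,j)$ that request $Q'$. Its mean is $J|\Omega|\beta(Q')$. The contributions of different values of $j$ are independent and lie in $[0,|\Omega|]$, so its standard deviation is at most $|\Omega|\sqrt J=o(J)$. The expected number of edges of $M_v$ with this $x$ is therefore
\[
\sum_{Q'}\E\min\{X_{Q'},J\}\ge(1/2-\epsilon-o(1))\,J|\Omega|.
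\]
By Lemma~\ref{lem:geo}, at least a $1-\epsilon$ fraction of all pairs $(x,v)$ have $v\in\Good(x+s(v))$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rs}]
Fix an outcome in which the average size of the matchings is at least $(1/2-2\epsilon)n$. No matching has more than $n$ edges, so at least $\epsilon|U|$ of them have size at least $(1/2-3\epsilon)n$. Keep only these. They are induced by Claim~\ref{clm:induced}. Finally,
\[
\log(\epsilon|U|)\ge(k\eta-o(1))\,d\log d,\qquad\log n=(k\eta+3+o(1))\,d\log d,
\]
and $k\eta/(k\eta+3)>1-\delta$ by the choice of $k$.
\end{proof}

\section{Consequences for Matching}

We include a version of the reduction of~\cite{GKK12} for completeness.

\begin{proposition}\label{prop:comm}
Fix $0<\epsilon<1/10$ and let $n$ be large. Suppose that the edges of a bipartite graph with $n$ vertices per side split into $t$ induced matchings of size at least $(1/2-\epsilon)n$. Then every one-way protocol with ratio $2/3+3\epsilon$ on graphs with $4n$ vertices uses $\Omega(\epsilon^2nt)$ bits.
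\end{proposition}

\begin{proof}
Trim the matchings $M_1,\dots,M_t$ to size $r=\lceil(1/2-\epsilon)n\rceil$. Alice receives each edge independently with probability $1-\epsilon$. Bob chooses a uniform $i\in[t]$. For each of the $2n-2r$ vertices not covered by $M_i$, he receives an edge joining it to a new vertex.

With probability $1-o(1)$, Alice has at least $(1-2\epsilon)r$ edges of $M_i$. The maximum matching then has size at least $(3/2-\epsilon)n$. Since $M_i$ is induced, any matching has at most $2n-2r\le(1+2\epsilon)n$ edges outside $M_i$. We have $(2/3+3\epsilon)(3/2-\epsilon)\ge1+3\epsilon$, so a correct output contains at least $\epsilon n$ edges of $M_i$, all held by Alice. Call such an output a \emph{success}.

Fix the protocol's coins so that success has probability at least $0.6$. Then, for at least a quarter of Alice's inputs by probability, Bob succeeds for at least $t/4$ indices $i$. A message determines Bob's output for every $i$. So for a fixed message and a fixed set of at least $t/4$ indices, the probability that all these outputs are successes is at most $(1-\epsilon)^{\epsilon nt/4}$. If messages have at most $S$ bits, a union bound gives
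\[
2^{S+1}\cdot2^t\cdot e^{-\epsilon^2nt/4}\ge1/4.
\]
Hence $S=\Omega(\epsilon^2nt)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
We may assume that $\epsilon$ and $\delta$ are small. If the conclusion fails, then \eqref{eq:hyp} holds for some $\gamma$. Apply Theorem~\ref{thm:rs} with parameters $\epsilon/9$ and $\delta/2$. For infinitely many $n$, it gives at least $n^{1-\delta/2}$ induced matchings of size at least $(1/2-\epsilon/3)n$. This contradicts the third item.

By Proposition~\ref{prop:comm}, ratio $2/3+\epsilon$ then needs $\Omega(n^{2-\delta/2})$ bits of one-way communication. Alice can send the memory of a streaming algorithm, so this contradicts the second item. She can also send a sparsifier using $O(\log n)$ bits per edge, so it contradicts the first.
\end{proof}

\section{Conclusion}

Below ratio $2/3$, the EDCS gives matching sparsifiers of linear size. We showed that above $2/3$, any polynomial saving over storing the whole graph would give a polynomial lower bound for Arthur--Merlin communication. The same holds for any polynomial saving in the number of linear-size matchings of an RS graph. Conversely, a protocol of cost $N^{0.33}$ for intersection size would show that the EDCS has the best possible ratio among all sparsifiers of truly subquadratic size.

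Whether such sparsifiers can beat $2/3$ remains open. One next step would be to construct them under a hardness assumption for Arthur--Merlin protocols.

\end{document}
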